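\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BA}{\mathbb{A}}\nc{\BC}{\mathbb{C}}\nc{\BN}{\mathbb{N}}
\nc{\BQ}{\mathbb{Q}}\nc{\BR}{\mathbb{R}}\nc{\BZ}{\mathbb{Z}}
\nc{\CA}{\mathcal{A}}\nc{\CC}{\mathcal{C}}\nc{\CI}{\mathcal{I}}
\nc{\CK}{\mathcal{K}}\nc{\CL}{\mathcal{L}}\nc{\CM}{\mathcal{M}}
\nc{\CR}{\mathcal{R}}\nc{\FS}{\mathcal{FS}}
\nc{\fB}{\mathfrak{B}}\nc{\fg}{\mathfrak{g}}\nc{\fh}{\mathfrak{h}}
\nc{\sE}{\mathsf{E}}\nc{\sF}{\mathsf{F}}\nc{\sk}{\mathsf{k}}
\nc{\ba}{\mathbf{a}}\nc{\bi}{\mathbf{i}}\nc{\bu}{\mathbf{u}}\nc{\bU}{\mathbf{U}}
\nc{\reg}{{\on{reg}}}\nc{\hgt}{\on{ht}}\nc{\re}{\on{Re}}\nc{\im}{\on{Im}}
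\nc{\sS}{\on{SS}}\nc{\iso}{\stackrel{\sim}{\longrightarrow}}

\title{The Coxeter structure on factorizable sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the singularities and the monodromy of the vanishing cycles of
an arbitrary factorizable sheaf, for any symmetric diagonal braiding and any
field of coefficients. For quantum groups this proves two conjectures of
Finkelberg and Schechtman: the vanishing cycles are smooth off the root
hyperplanes for every value of the parameter, and the equivalence with modules
over the small quantum group respects the Coxeter structures.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
R.~Bezrukavnikov, M.~Finkelberg and V.~Schechtman~\cite{bfs} constructed an
equivalence $\Phi$ from the category $\FS$ of factorizable sheaves to the
category $\CC$ of graded modules over the small quantum group with parameter
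$\zeta$. The weight spaces of $\Phi(\CM)$ are the vanishing cycles of the sum
of the coordinates on a configuration space. Finkelberg and
Schechtman~\cite{fs} let this linear function vary in the Cartan subalgebra
$\fh$. They proved that the vanishing cycles are smooth off the root
hyperplanes if $\zeta$ is close enough to $1$~\cite[Theorem~5.5]{fs}, and
conjectured this for all $\zeta$~\cite[Conjecture~5.6]{fs}. Smoothness gives a
Coxeter structure on $\FS$. Their main conjecture~\cite[1.1, 7.1]{fs} says that
$\Phi$ carries it to the Coxeter structure on $\CC$ defined by Lusztig's
symmetries.

For a formal parameter this is a consequence of V.~Toledano Laredo's
computation of the monodromy of the Casimir connection~\cite{tl}. A.~Appel and
Toledano Laredo extended that computation to symmetrizable Kac--Moody
algebras~\cite{at1} and to the action of pure braid groups on category
$\mathcal O$~\cite{at2}.

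We prove both conjectures by a topological argument. It applies to all objects
of $\FS$, simple or not, and to the restriction functors to all Levi
subalgebras. It also needs no Lie algebra: for an arbitrary braiding of diagonal
type we find the singular hyperplanes and a closed formula for the monodromy.

\subsection{}\label{precise}
We now state the results. Let $\sk$ be a field, $I$ a finite set, and
$q_{ij}=q_{ji}\in\sk^\times$ for $i,j\in I$. These scalars define a bicharacter
$q$ on the lattice $\BZ[I]$ with basis $\alpha_i$. We fix a group of weights
$X\supset\BZ[I]$ and an extension of $q$ to $X\times\BZ[I]$, and write its
arguments in either order. Let $\fB=\bigoplus_{\gamma\in\BN[I]}\fB^\gamma$ be
the Nichols algebra of $q$. It has generators $x_i$, a coproduct $\Delta$, a
nondegenerate symmetric form, and a set of positive roots
(see~\ref{nichols}).

For $\beta\in\BN[I]$ let $\BA^\beta$ be the space of $I$-coloured divisors
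$t=(t_{i,r})$ of degree $\beta$ on $\BC$. A factorizable sheaf $\CM$ of highest
weight $\lambda$ is a compatible collection of perverse sheaves $\CM^\beta$ on
these spaces, with coefficients in $\sk$ (see~\ref{fact}). An example is the
intermediate extension $\CI_\lambda^\beta$ of the rank one local system with the
following counterclockwise monodromies: $q_{ij}^{-2}$ for points of distinct
colours $i,j$; $-q_{ii}^{-1}$ for an exchange of two points of colour $i$; and
$q(\lambda,\alpha_i)^2$ for a point of colour $i$ and the origin. The case
of~\cite{fs} is $q(\mu,\gamma)=\zeta^{\mu\cdot\gamma}$.

Put $\fh=\BC^I$, $\alpha_i(z)=z_i$, and
$f(z,t)=f_z(t)=\sum z_it_{i,r}$. For $J\subset I$ let $\fh_{I/J}$ be the
subspace where $z_j=0$ for $j\in J$. Let $\fh_{I/J}^\reg$ be its subset where no
root outside $\BN[J]$ vanishes, and put $\fh^\reg=\fh^\reg_{I/\emptyset}$. If
there are infinitely many roots, we fix a bound on the degrees $\beta$ and use
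only the roots below that bound. Let $\beta_J$ be the $J$-part of $\beta$. We
embed $\BA^{\beta_J}$ in $\BA^\beta$ by placing the remaining points at $0$.

\begin{ThmA}
{\rm (a)} For every factorizable sheaf $\CM$, the vanishing cycles of $f$ on the
pullback of $\CM^\beta$ to $\fh_{I/J}^\reg\times\BA^\beta$ are supported on
$\fh_{I/J}^\reg\times\BA^{\beta_J}$ and are smooth along $\fh_{I/J}^\reg$.

{\rm (b)} No hyperplane can be omitted. If $\sk$ is infinite, $\alpha$ is the
smallest root on its ray, and the scalars $q(\lambda,\alpha_i)$ are generic, then
the local system on $\fh^\reg$ attached to $\CI^\alpha_\lambda$ has nontrivial
monodromy around $\alpha^\perp$.

{\rm (c)} If $q_{ij}=\zeta^{\alpha_i\cdot\alpha_j}$ for a symmetrizable
Kac--Moody algebra $\fg$ and any $\zeta\in\sk^\times$, then every root of $\fB$
is proportional to a root of $\fg$.
\end{ThmA}

Parts (a) and (c) contain~\cite[Conjecture~5.6]{fs}.

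Let $\fh_+$ be the real chamber where all $z_i>0$. The stalk of our local
systems at $\fh_+$ is $\Phi(\CM)=M=\bigoplus M^\beta$. It carries operators
$\theta_i,\epsilon_i$ of degrees $\pm\alpha_i$, and $K_i$ acts on $M^\beta$ by
$q(\lambda-\beta,\alpha_i)$. We shall see that
\begin{equation}\label{FE}
\sF(x_i)=-\theta_iK_i,\qquad \sE(x_i)=-K_i\epsilon_i
\end{equation}
define a homomorphism $\sF$ and an antihomomorphism $\sE$ from $\fB$ to
$\on{End}M$.

Call a real point $z\in\fh$ {\em generic} if $\gamma(z)\ne0$ for all nonzero
$\gamma\in\BN[I]$. For such $z$ put
\begin{equation}\label{Omega}
C_z=\Big\{b\in\fB:\ \Delta b\in\bigoplus_{\gamma(z)\le0}\fB^\gamma\otimes\fB\Big\},
\qquad \Omega_z=\sum_c\sF(c)\,\sE(c^*).
\end{equation}
The form is nondegenerate on $C_z$ (Lemma~\ref{slope}), and $c,c^*$ run over
dual homogeneous bases of $C_z$. The sum is finite on each $M^\beta$. Let
$p_z^\pm$ be a path from $\fh_+$ to $z$ whose interior lies in the convex set
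where $\mp\im z_i>0$ for all $i$. These are the paths $\gamma^\pm$
of~\cite{fs}, labelled so as to agree with the computations
in~\cite[Section~2]{fs}.

\begin{ThmB}
For every factorizable sheaf $\CM$, the monodromy of $\Phi(\CM)$ along
$(p_z^-)^{-1}p_z^+$ is $\Omega_z$. These loops generate $\pi_1(\fh^\reg,\fh_+)$.
\end{ThmB}

Now let $q_{ij}=\zeta^{\alpha_i\cdot\alpha_j}$ come from a symmetrizable Cartan
matrix $(a_{ij})$ with Weyl group $W$. Put
$\zeta_i=\zeta^{\alpha_i\cdot\alpha_i/2}$ and assume
\begin{equation}\label{star}
\zeta_i^{2n}\ne1\quad\text{for all }i,j\text{ and }1\le n\le\max(1,-a_{ij}).
\end{equation}
This ensures that Lusztig's symmetries preserve the small quantum group
$\dot\bu$ inside the big quantum group $\dot\bU_\zeta$. The generators act on $M$
by $F_i=\theta_i$ and $E_i=K_i\epsilon_i/(\zeta_i-\zeta_i^{-1})$.

\begin{ThmC}
Assume~\eqref{star}.

{\rm (a)} For $z\in w\fh_+$ the operator $\Omega_z$ is given by a series
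$\Omega_w$ in $E_i,F_i,K_i$ which acts on every integrable
$\dot\bU_\zeta$-module as $(T'_{w^{-1},-1})^{-1}T'_{w^{-1},1}$. In particular,
if $\Phi(\CM)$ is the restriction of an integrable module $V$, then the stalks
at $z$ can be identified with the spaces $V_{w(\lambda-\beta)}$ in such a way
that $p_z^\pm$ acts by $T'_{w^{-1},\pm1}$.

{\rm (b)} Let $(a_{ij})$ be of finite type and $\zeta$ a root of unity. Then the
functors $\Phi_J\colon\FS_J\to\CC_J$, $J\subset I$, take the Coxeter structure
on factorizable sheaves to the Coxeter structure of~\cite[4.4]{fs}.
\end{ThmC}

The data compared in (b) are listed in~\ref{coxeter}. They include the
isomorphisms for iterated vanishing cycles, which~\cite{fs} obtains from
$D$-modules. We use their topological form, constructed in
Proposition~\ref{iterate}.

\subsection{}
The idea is to compute all stalks inside one larger space $N$, the cohomology of
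$\CM$ supported on purely imaginary divisors. It is a Hopf bimodule over $\fB$.
Every real stalk is a quotient of $N$, and the two spaces of coinvariants of $N$
are the flat sections on the two sides of the real locus. Theorem~B then reduces
to comparing left and right coinvariants.

Several ingredients are known. Bialgebras were obtained from hyperbolic stalks
in~\cite{bfs}, and in general by M.~Kapranov and Schechtman~\cite{ksch}, who also
indicate the extension to Yetter--Drinfeld modules. Similar Hopf bimodules occur
for screening operators in~\cite{st}. Lemma~\ref{cells} adapts to symmetric
products a formula of Finkelberg, Kapranov and
Schechtman~\cite[Section~2]{fks}. Decompositions of Nichols algebras like that of
Lemma~\ref{slope} appear in~\cite{hs,aah}. The operators $\Omega_z$ are
truncations of the quantum Casimir operator~\cite[6.1]{lu}. Their computation in
root vectors parallels the factorization of the $R$-matrix in~\cite{kr,ls}, and
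quantum Casimirs were used to define pure braid group actions in~\cite{at2}.

\subsection{}
Section~\ref{S:ex} works out the case of two points. Section~\ref{S:alg}
contains the Hopf algebra and the comparison with Lusztig's symmetries. In
Section~\ref{S:top} we attach a Hopf bimodule to a factorizable sheaf.
Theorems~A and~B are proved in Section~\ref{S:micro}, and Theorem~C in
Section~\ref{S:iter}. Section~\ref{S:disc} comments on their scope.

\section{An example}\label{S:ex}

\subsection{Algebra}
Let $I=\{1,2\}$, and consider only degrees $\le\alpha_1+\alpha_2$. Put
$s=q_{12}$, $a=q(\lambda,\alpha_1)$, $b=q(\lambda,\alpha_2)$. For $z$ near
$(-1,2)$ the space $C_z$ is spanned by $1,x_1$. For $z'$ near $(-2,1)$ one must
add $c=x_1x_2-sx_2x_1$, which has $(c,c)=1-s^2$. Take $m\in M^0$ and put
$u=\theta_1\theta_2m$, $u'=\theta_2\theta_1m$. Relation~\eqref{rel} below gives
\begin{align*}
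\Omega_zu&=a^2s^{-2}u,& \Omega_zu'&=u'+s^{-1}(a^2-1)u,\\
\Omega_{z'}u&=a^2b^2s^{-2}u-a^2s^{-1}(b^2-1)u',& \Omega_{z'}u'&=a^2u'.
\end{align*}

\subsection{Topology}
The configuration space is a plane with three lines, and the monodromies around
them are $a^2,b^2,s^{-2}$. For $a=v^{\mu_1}$, $b=v^{\mu_2}$, $s=v^{-1}$, the
operators above agree with the products of the half-monodromies found
in~\cite[Lemmas~2.2, 2.4]{fs}. If $s^2=1$, then $c=0$, the degree
$\alpha_1+\alpha_2$ is not a root, and $\Omega_z=\Omega_{z'}$. Accordingly, the
intermediate extension is then not singular along the diagonal, and its vanishing
cycles are not singular along $z_1+z_2=0$.

\section{Algebra}\label{S:alg}

\subsection{Nichols algebras}\label{nichols}
We write $|b|$ for the degree of $b$, $\hgt$ for the sum of the coordinates of a
degree, and $\delta\le\gamma$ if $\gamma-\delta\in\BN[I]$. Tensors are multiplied
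by the rule
\begin{equation}\label{twist}
(a\otimes b)(a'\otimes b')=q(|b|,|a'|)\,aa'\otimes bb'.
\end{equation}
The free algebra on the $x_i$ has a coproduct
$\Delta b=\sum b_{(1)}\otimes b_{(2)}$ for which the $x_i$ are primitive. It has
a symmetric form with $(x_i,x_j)=\delta_{ij}$ and
$(b,b'b'')=\sum(b_{(1)},b')(b_{(2)},b'')$. The algebra $\fB$ is its quotient by
the radical. Equivalently, $\fB$ is the graded quotient bialgebra whose primitive
elements are the linear combinations of the $x_i$. A superscript $+$ on an
algebra denotes its augmentation ideal.

By Kharchenko's PBW theorem~\cite{kh}, the Hilbert series of $\fB$ is a product
of factors $1+e^\alpha+\dots+e^{(h-1)\alpha}$ with $2\le h\le\infty$, one for
each PBW generator. The degrees $\alpha$ are the positive
{\em roots}~\cite{he}. We use nothing about them except this product formula.

Fix a generic $z$. Let $\fB_>,\fB_\ge,\fB_<,\fB_\le$ be the sums of the
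$\fB^\gamma$ with the indicated sign of $\gamma(z)$. Together with $C_z$ we
consider $A_z=\{b:\Delta b\in\fB\otimes\fB_\ge\}$.

\begin{Lem}\label{slope}
{\rm (a)} $A_z$ and $C_z$ are subalgebras, $\Delta A_z\subset\fB\otimes A_z$,
$\Delta C_z\subset C_z\otimes\fB$, and the multiplication
$A_z\otimes C_z\to\fB$ is bijective.

{\rm (b)} $\fB=C_z\oplus\fB_>\fB$ is an orthogonal decomposition. The Hilbert
series of $C_z$ is the product of the factors with $\alpha(z)<0$.

{\rm (c)} Let $\pi_z$ be the orthogonal projection to $C_z$. For a word $b$ in
the $x_i$, the element $\pi_z(b)$ is a linear combination of words whose
coefficients are universal polynomials in $\BZ[q_{ij}]$.
\end{Lem}

\begin{proof}
(a) The first assertions follow from multiplicativity and coassociativity of
$\Delta$. The {\em top part} of a nonzero tensor in $\fB\otimes\fB$ will mean the
sum of its components whose first degree has the largest value at $z$. For
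homogeneous $a\in A_z$, $c\in C_z$, the first degree of a term of $\Delta(ac)$ is
$|a|-|a_{(2)}|+|c_{(1)}|$. Its value at $z$ is at most $|a|(z)$, with equality
only for the term $a\otimes c$. Hence a nonzero tensor in $A_z\otimes C_z$ has
the same top part as the coproduct of its product. This proves injectivity.

Let $0\ne b\in\fB^\gamma$, and let $\sum a_k\otimes c_k$ be the top part of
$\Delta b$. Apply $\Delta$ to its first factor. By coassociativity and
maximality, no resulting component has middle degree negative at $z$. Similarly,
after applying $\Delta$ to the second factor, no component has middle degree
positive at $z$. So the top part lies in $A_z\otimes C_z$. Subtracting
$\sum a_kc_k$ from $b$ lowers the largest value. Only finitely many values occur,
so surjectivity follows.

(b) We have $A_z\subset\fB_\ge$ and $C_z\subset\fB_\le$. Thus (a) gives
$\fB_>\fB=A_z^+\fB=A_z^+C_z$, and likewise $\fB\fB_<=A_zC_z^+$. By definition
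$C_z$ is the orthogonal of $\fB_>\fB$. A series with constant term $1$ has a
unique factorization into two such series supported in $\gamma(z)\ge0$ and
$\gamma(z)\le0$, as one sees by taking logarithms. This determines the Hilbert
series of $C_z$.

(c) Let $\pi'_z$ be the projection to $A_z$ along $\fB\fB_<$. Then
$(\pi'_z\otimes\pi_z)\Delta(ac)=a\otimes c$, so
$b=\sum\pi'_z(b_{(1)})\pi_z(b_{(2)})$ for all $b$. In degree $\gamma\ne0$ one of
$\pi_z,\pi'_z$ is zero, according to the sign of $\gamma(z)$. The identity
expresses the other through lower degrees.
\end{proof}

For $\gamma\ne0$, call a real point $y\in\gamma^\perp$ {\em general} if it lies
on no other hyperplane $\delta^\perp$ with $0<\delta\le\gamma$. We denote by
$z_\pm$ generic points close to $y$ with $\pm\gamma(z_\pm)>0$.

\begin{Cor}\label{wall}
{\rm (a)} If $y$ is general and
$\fB^\gamma\ne\sum_{\delta(y)>0}\fB^\delta\fB^{\gamma-\delta}$, then $\gamma$ is
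proportional to a root $\alpha\le\gamma$.

{\rm (b)} Theorem~{\rm A(c)} holds.
\end{Cor}

\begin{proof}
(a) The hypothesis says that $C_{z_-}^\gamma\ne0$, whereas $C_{z_+}^\gamma=0$.
By Lemma~\ref{slope}(b), some root $\alpha\le\gamma$ separates $z_+$ from $z_-$.

(b) If $\gamma$ is a root, then $\pi_{z_-}\ne0$ on $\fB^\gamma$ by
Lemma~\ref{slope}(b). Let $\fB_v$ be the Nichols algebra of
$v^{\alpha_i\cdot\alpha_j}$ over $\BQ(v)$. An element of the radical defined over
$\BZ[v^{\pm1}]$ specializes to an element of the radical. So
Lemma~\ref{slope}(c) shows that $\pi_{z_-}\ne0$ on $\fB_v^\gamma$. The Hilbert
series of $\fB_v$ is that of the positive part of
$U(\fg)$~\cite[33.1.3]{lu}. The argument of (a) now shows that $\gamma$ is
proportional to a root of $\fg$.
\end{proof}

\subsection{Hopf bimodules}
Let $N=\bigoplus_{\beta\in\BN[I]}N^\beta$ have finite-dimensional components,
and put $|n|=\beta-\lambda$ for $n\in N^\beta$. We call $N$ a {\em Hopf bimodule}
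if it is a graded $\fB$-bimodule and $\fB$-bicomodule, and both coactions
$\Delta_l\colon N\to\fB\otimes N$ and $\Delta_r\colon N\to N\otimes\fB$ satisfy
$\Delta_\bullet(anb)=\Delta(a)\Delta_\bullet(n)\Delta(b)$ under the
rule~\eqref{twist}. Put
$$M=N/\fB^+N,\quad N_l=\{n:\Delta_ln=1\otimes n\},\quad
N_r=\{n:\Delta_rn=n\otimes1\}.$$
We recall the fundamental theorem of Hopf modules in this setting.

\begin{Lem}\label{hopf}
The projections $N_l\to M$, $N_r\to M$, $N_l\to N/N\fB^+$ and the
multiplications $\fB\otimes N_l\to N$, $N_l\otimes\fB\to N$ are bijective.
\end{Lem}

\begin{proof}
Consider the right action and the left coaction; the other pairs are treated in
the same way. Let $V$ be a graded complement to $N\fB^+$. The multiplication
$V\otimes\fB\to N$ is onto. Its composition with the map
$\kappa\colon N\to\fB\otimes N/N\fB^+$ induced by $\Delta_l$ is triangular with
respect to the degree in $V$, with invertible diagonal. So both maps are
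bijective. Since $\kappa$ is a map of left comodules, $N_l\iso N/N\fB^+$, and we
may take $V=N_l$.
\end{proof}

Let $m_l\in N_l$ and $m_r\in N_r$ be the lifts of $m\in M$. Let $\theta_i$ be the
right multiplication by $x_i$ on $M$. The coactions commute, so we can define
$\epsilon_i$ by
$$\Delta_r(m_l)=m_l\otimes1+\sum_i(\epsilon_im)_l\otimes x_i+\cdots.$$
We have $(\theta_im)_l=m_lx_i-x_i(K_i^{-1}m)_l$. Applying $\Delta_r$ and reducing
modulo $\fB^+N$ gives
\begin{equation}\label{rel}
\epsilon_j\theta_i-q_{ij}\theta_i\epsilon_j=\delta_{ij}(1-K_i^{-2}).
\end{equation}

\begin{Prop}\label{key}
Formulas~\eqref{FE} define a homomorphism $\sF$ and an antihomomorphism $\sE$.
For generic $z$ and $m\in M$,
$$m_r\equiv(\Omega_zm)_l\pmod{\fB_>N+N\fB_<}.$$
\end{Prop}

\begin{proof}
Define $\sF$ by transporting the left action from $N/N\fB^+\simeq N_l\simeq M$.
The formula for $(\theta_im)_l$ shows that $\sF(x_i)=-\theta_iK_i$. We have
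$\kappa(bm_l)=\sum b_{(1)}\otimes\sF(b_{(2)})m$ and
$\kappa(m_lb)=q(|m|,|b|)\,b\otimes m$. Hence
\begin{equation}\label{move}
bm_l=\sum q(|b_{(1)}|,|b_{(2)}|+|m|)^{-1}\,(\sF(b_{(2)})m)_l\,b_{(1)}.
\end{equation}

The left coaction preserves $N_r$. Define $\sE(b)$ on $M\simeq N_r$ by pairing
$b$ with the first factor of $\Delta_l$. This is an antihomomorphism by
coassociativity. The map $N\to\fB\otimes M$ induced by $\Delta_l$ is inverse to
$b\otimes m\mapsto bm_l$. So for dual bases $b,b^*$ of $\fB$ we get
\begin{equation}\label{lift}
m_r=\sum_b b\,(\sE(b^*)m)_l.
\end{equation}
Apply $\Delta_r$, take the coefficient of $x_i$ in the second factor, and reduce
modulo $\fB^+N$. The result is $0=\epsilon_im+K_i^{-1}\sE(x_i)m$, as required.

Finally choose the basis in~\eqref{lift} according to Lemma~\ref{slope}(b).
Modulo $\fB_>N$ only the terms with $b=c\in C_z$ survive. In~\eqref{move} for
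$b=c$, each $c_{(1)}$ of nonzero degree lies in $\fB_<$. Thus
$cm'_l\equiv(\sF(c)m')_l$ modulo $N\fB_<$ for every $m'\in M$.
\end{proof}

\subsection{Lusztig's symmetries}\label{lusztig}
For the rest of this section assume~\eqref{star}. We follow the notation
of~\cite{lu}, but write $K_i$ for $\tilde K_i$ and $T_w^\pm$ for $T''_{w,\pm1}$.
Thus $T_w^\pm=(T'_{w^{-1},\mp1})^{-1}$. The algebra $\fB_v$ is Lusztig's
$\mathbf f$, with its embeddings $b\mapsto b^\pm$ in $\bU$ and its
antiautomorphism $\sigma$. On degree $\gamma=\sum\gamma_i\alpha_i$ our form is
$\nu_\gamma=\prod(1-v_i^{-2})^{\gamma_i}$ times his. Let $\rho$ be the linear
function with $\rho(\alpha_i)=\alpha_i\cdot\alpha_i/2$. In $\bU$,
formulas~\eqref{FE} read $\sF(x_i)=-F_iK_i$ and $\sE(x_i)=-(v_i-v_i^{-1})E_i$.
Hence for $b\in\fB_v^\gamma$,
\begin{equation}\label{FEv}
\sF(b)=(-1)^{\hgt\gamma}v^{\rho(\gamma)-\gamma\cdot\gamma/2}\,b^-K_\gamma,\qquad
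\sE(b)=(-1)^{\hgt\gamma}v^{\rho(\gamma)}\nu_\gamma\,\sigma(b)^+.
\end{equation}

Fix a reduced word $w=s_{i_1}\cdots s_{i_n}$. Put
$w_k=s_{i_1}\cdots s_{i_{k-1}}$ and $\beta_k=w_k\alpha_{i_k}$. Define
$y_k\in\fB_v^{\beta_k}$ by $y_k^+=T^+_{w_k}(E_{i_k})$.
By~\cite[38.2.3, 40.1.3]{lu} the monomials $y^\ba=y_n^{a_n}\cdots y_1^{a_1}$ are
pairwise orthogonal, and
\begin{equation}\label{norm}
(y^\ba,y^\ba)=\prod_kv_{i_k}^{a_k(a_k-1)/2}\,[a_k]^!_{i_k}\,(y_k,y_k)^{a_k},
\qquad (y_k,y_k)=\frac{\nu_{\beta_k}}{1-v_{i_k}^{-2}}.
\end{equation}

Let $\CA$ be the localization of $\BZ[v^{\pm1}]$ at the kernel of
$v\mapsto\zeta$. By~\eqref{star} and the formulas of~\cite[37.1.3]{lu}, the
$T_i^\pm$ preserve the $\CA$-subalgebra of $\bU$ generated by
$E_i,F_i,K_i^{\pm1}$. Its triangular decomposition shows that the $y_k$ are
polynomials in the $x_i$ over $\CA$. We can therefore set $v=\zeta$ and define
$$\Omega_w=\sum_\ba\frac{\sF(y^\ba)\,\sE(y^\ba)}{(y^\ba,y^\ba)},$$
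where the sum is over those $\ba$ for which the denominator is nonzero at
$\zeta$.

\begin{Lem}\label{pbw}
If $z\in w\fh_+$ is generic, these $y^\ba$ form a basis of $C_z$. Hence
$\Omega_z=\Omega_w$ on $M$ for every Hopf bimodule $N$.
\end{Lem}

\begin{proof}
First work over $\BQ(v)$. The positive roots of $\fg$ which are negative at $z$
are $\beta_1,\dots,\beta_n$. By~\cite[5.3.4, 37.3.2]{lu}, the coproduct of
$T_i^+(u)$ is obtained from $(T_i^+\otimes T_i^+)\Delta(u)$ by conjugation with a
series whose terms have weights $(r\alpha_i,-r\alpha_i)$, $r\ge0$. By induction,
the first degrees in $\Delta(y_k)$ lie in $\BN\beta_1+\dots+\BN\beta_k$. So
$y_k\in C_z$. By~\eqref{norm} and the Hilbert series in Lemma~\ref{slope}(b), all
the $y^\ba$ form an orthogonal basis of $C_z$. Thus for a word $b$,
$$\pi_z(b)=\sum_\ba\frac{(b,y^\ba)}{(y^\ba,y^\ba)}\,y^\ba .$$

The element $y^\ba/\prod[a_k]^!_{i_k}$ lies in Lusztig's integral
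form~\cite[41.1.3]{lu}. This form is stable under $\Delta$, so its pairings with
$b$ lie in $\BZ[v^{\pm1}]$. By~\eqref{norm}, $(y^\ba,y^\ba)$ equals
$\prod[a_k]^!_{i_k}$ up to a unit of $\CA$. Hence the coefficients above lie in
$\CA$. By Lemma~\ref{slope}(c) the projection $\pi_z$ commutes with
specialization, so the $y^\ba$ span $C_z$ at $v=\zeta$. They are orthogonal and
the form on $C_z$ is nondegenerate. Therefore those of norm zero vanish, and the
others form a basis.
\end{proof}

\begin{Prop}\label{symm}
On every integrable $\dot\bU_\zeta$-module, $\Omega_w=T_w^+(T_w^-)^{-1}$.
\end{Prop}

\begin{proof}
Let $w=s_i$, and drop the index $i$. We have
$$\Omega_s=\sum_{a\ge0}v^{-3a(a-1)/2}(v-v^{-1})^a\,[a]^!\,F^{(a)}K^aE^{(a)},$$
since the terms omitted from the definition vanish at $\zeta$. Work first over
$\BQ(v)$. Let $\eta$ be a highest vector of weight $j+h$, and put $Y=v^{2h+2}$.
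On $F^{(j)}\eta$ the sum acts by
$$\sum_a\binom ja_{v^{-2}}(Y-1)(Y-v^{-2})\cdots(Y-v^{2-2a})=Y^j,$$
by the $q$-binomial theorem. By~\cite[5.2.2]{lu}, $(T'_{-1})^{-1}T'_1$ acts by
the same scalar. So the identity holds on finite-dimensional modules over
$\BQ(v)$, and hence on the integral modules ${}^\omega\Lambda_a\otimes\Lambda_b$
and their specializations. Every vector of an integrable module lies in a
homomorphic image of one of these~\cite[31.2.7]{lu}. This settles rank one.

In general put $w'=w_n$ and $i=i_n$. By~\cite[37.2.4]{lu} we have
$y_n^-=T'_{w',1}(F_i)$ and $\sigma(y_n)^+=T'_{w',-1}(E_i)$. The same reference
gives, for $u\in\bU$ of weight $\mu$,
$$T''_{w',e}(u)=(-1)^{\hgt(\mu-w'\mu)}v^{e\rho(\mu-w'\mu)}\,T'_{w',e}(u).$$
Substituting in~\eqref{FEv} and using~\eqref{norm}, we find
$$\sF(y_n)=T^+_{w'}(\sF(x_i)),\qquad \sE(y_n)/(y_n,y_n)=T^-_{w'}(\sE(x_i)).$$
By induction $\Omega_{w'}=T^+_{w'}(T^-_{w'})^{-1}$. Summing over $a$ with
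$[a]^!_i\ne0$, we obtain
$$\Omega_w=\sum_a\frac{T^+_{w'}(\sF(x_i^a))\;\Omega_{w'}\;T^-_{w'}(\sE(x_i^a))}
{(x_i^a,x_i^a)}=T^+_{w'}\,\Omega_{s_i}\,(T^-_{w'})^{-1}=T_w^+(T_w^-)^{-1}.
\qedhere$$
\end{proof}

Lemma~\ref{pbw} and Proposition~\ref{symm} give the first assertion of
Theorem~C(a).

\section{Topology}\label{S:top}

\subsection{Factorizable sheaves}\label{fact}
We stratify $\BA^\beta$ by the multiplicity of a divisor at $0$ and the unordered
collection of its other multiplicities. These are elements of $\BN[I]$. For
$Q\subset\BC$, let $Q^\beta$ be the set of divisors supported in $Q$. We write
$\bi=\sqrt{-1}$.

Given degrees $\gamma_1,\dots,\gamma_n$, let $\CL$ be the following rank one
local system on configurations of $n$ distinct labelled points. It is trivialized
wherever the real parts are distinct. When the points $r,s$ exchange their
horizontal order counterclockwise, the transport is
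$q(\gamma_r,\gamma_s)^{-1}$. Let $\CI^\gamma$ be the intermediate extension of
$\CL\otimes\sk[1]^{\boxtimes\hgt\gamma}$ from the multiplicity free divisors in
$\BA^\gamma$. The Koszul rule accounts for the minus sign in~\ref{precise}.

For disjoint convex open sets $U_r\subset\BC$, the restriction of $\CI^\gamma$ to
$\prod U_r^{\gamma_r}$ is $L\otimes\boxtimes_r\CI^{\gamma_r}$, where $L$ is the
line of sections of $\CL$ on $\prod U_r$. A {\em factorizable sheaf} of highest
weight $\lambda$ consists of perverse sheaves $\CM^\beta$, smooth along the
strata, and isomorphisms
\begin{equation}\label{factor}
\CM^\beta|_{U_0^{\gamma_0}\times\dots\times U_n^{\gamma_n}}\simeq
L\otimes\CM^{\gamma_0}\boxtimes\CI^{\gamma_1}\boxtimes\dots\boxtimes
\CI^{\gamma_n}\qquad(0\in U_0).
\end{equation}
Here $L$ is formed with the degree $\gamma_0-\lambda$ in $U_0$. The isomorphisms
must be compatible with renumbering and with passage to smaller convex sets.
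Shrinking $U_0$ to a small disc relates this to the definition by a disc and an
annulus in~\cite[5.3]{fs}. Direct sums over several highest weights are treated
termwise.

We shall also use the decomposition $\BA^\gamma=\BA^1\times\BA_0^\gamma$, where
$\BA_0^\gamma$ consists of the divisors with barycentre $0$. By translation
invariance $\CI^\gamma=\sk[1]\boxtimes\CI_0^\gamma$.

For locally closed $Z\subset\BA^\beta$ we abbreviate
$R\Gamma_Z(\BA^\beta,\CM^\beta)$ to $R\Gamma_Z$, and its cohomology to $H_Z$. Let
$\re\colon\BA^\beta\to\BR^\beta$ take real parts. A {\em rectangle} is the
product of a compact horizontal interval, possibly a point, and an open vertical
interval, possibly infinite.

\begin{Lem}\label{pure}
The complex $N^\beta=R\Gamma_{(\bi\BR)^\beta}$ is concentrated in degree $0$. The
natural maps identify it with $R\Gamma_{\re^{-1}(D)}$ for every compact
$D\subset\BR^\beta$ star-shaped about $0$, with
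$R\Gamma_c(\BR^\beta,\CM^\beta)$, and with $R\Gamma_{Q^\beta}$ for every
rectangle $Q\ni0$.
\end{Lem}

\begin{proof}
Horizontal and vertical dilations of $\BC$ separately preserve the strata. If a
complex is locally constant on the orbits of $\BR_{>0}$, its cohomology is
unchanged by restriction to an open set meeting every orbit in a nonempty
interval~\cite[Corollary~3.7.3]{ks}. Vertical dilations thus show that
$R\re_*\CM^\beta=\CM^\beta|_{\BR^\beta}$, and that the vertical side of $Q$ does
not matter. Horizontal dilations, applied to
$\BR^\beta\setminus D\subset\BR^\beta\setminus0$, give the remaining
identifications.

A stratum of complex dimension $d$ meets $\BR^\beta$ and $(\bi\BR)^\beta$ in real
dimension $d$. The two perversity conditions therefore place
$R\Gamma_c(\BR^\beta,\CM^\beta)$ in degrees $\le0$ and
$R\Gamma_{(\bi\BR)^\beta}$ in degrees $\ge0$.
\end{proof}

\subsection{The Hopf bimodule of a factorizable sheaf}\label{bimod}
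Put $N=N(\CM)=\bigoplus N^\beta$, and define $B=\bigoplus B^\gamma$ in the same
way from $\CI$. For $\CI$ the rectangle need not contain $0$. For the unions of
rectangles considered below, \eqref{factor} and the K\"unneth formula express
$\bigoplus_\beta R\Gamma_{Q^\beta}$ as a tensor product. It has a factor $N$ for
the rectangle containing $0$ and a factor $B$ for each of the others. For a row of
rectangles the line $L$ is already trivialized. For a column we trivialize it by
moving the higher points slightly to the right, and list the factors from bottom
to top.

A row of two rectangles is closed in a wider rectangle. Enlarging the support
gives a product on $B$ and two actions on $N$. A column of two rectangles is open
in a taller rectangle. Restriction gives a coproduct on $B$ and two coactions on
$N$. Rows and columns of three rectangles give associativity and coassociativity.

Now take a $2\times2$ array of rectangles. Enlarging the support commutes with
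restriction, so it remains to compare two trivializations of $L$. One lists the
rectangles by columns and the other by rows. To pass from the first to the second,
the upper left point moves clockwise past the lower right one. This gives exactly
the factor in~\eqref{twist}. Thus $B$ is a bialgebra, and the four possible
positions of $0$ give the axioms of a Hopf bimodule for $N$.

By Lemma~\ref{pure} and~\eqref{factor}, the $!$-restriction of $\CM^\beta$ to
$(\bi\BR)^\beta$ is a sheaf, with space of sections $N^\beta$. The components of
$\Delta_ln$ other than $1\otimes n$ are the restrictions of $n$ to open sets of
divisors having a point below $0$. These open sets cover all such divisors. The
same holds for $\Delta_r$ and points above $0$. Hence
\begin{equation}\label{coinv}
N_l^\beta=H^0_{(\bi\BR_{\ge0})^\beta},\qquad
N_r^\beta=H^0_{(\bi\BR_{\le0})^\beta}.
\end{equation}

We use the following model for vanishing cycles:
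$$\phi_f\CK=(R\Gamma_{\{\re f\le0\}}\CK)|_{f=0},$$
extended by zero when convenient. It preserves
perversity~\cite[Exercise~VIII.13, Corollary~10.3.13]{ks}. By dilation
invariance, the stalk of $\phi_{f_z}\CM^\beta$ at the origin is
$R\Gamma_{\{\re f_z\le0\}}$.

\begin{Lem}\label{cells}
{\rm (a)} For real $z$ the map $N^\beta\to H^0(\phi_{f_z}\CM^\beta)_0$ is onto,
with kernel
$$\sum_{\delta\ne0,\ \delta(z)\ge0}B^\delta N^{\beta-\delta}+
\sum_{\delta\ne0,\ \delta(z)\le0}N^{\beta-\delta}B^\delta.$$

{\rm (b)} For real $y\in\gamma^\perp$, the space $H^0(\phi_{f_y}\CI_0^\gamma)_0$
is the quotient of $B^\gamma$ by the sum of the $B^\delta B^{\gamma-\delta}$ with
$0<\delta<\gamma$ and $\delta(y)\ge0$.
\end{Lem}

\begin{proof}
(a) Put $\CK=R\re_*\CM^\beta$. The strata cut $\BR^\beta$ into cells $P$, which
are open convex cones with $f_z$ linear on each. The costalk of $\CK$ at a point
of $P$ is a tensor product $G_P$ of components of $N$ and $B$, in degree $0$. So
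the $!$-restriction of $\CK$ to $P$ is the constant complex $G_P[\dim P]$. The
cohomology with support in $P\cap\{f_z\le0\}$ is therefore $G_P[\dim P]$ if
$f_z\le0$ on $P$. Otherwise it is zero, because $P\cap\{f_z>0\}$ is convex and
nonempty.

Filter by the dimension of the cells. We see that $H^0$ is the quotient of
$N^\beta=H^0_{\{0\}}(\CK)$ by the kernels of the maps to
$H^0_{\overline P}(\CK)$, for the rays $P$ on which $f_z\le0$. Such a ray is
spanned by the divisor $a$ which has multiplicity $\delta$ at $\mp1$ and the rest
at $0$, where $\pm\delta(z)\ge0$. In the exact sequence
$$H^0_{\{a\}}(\CK)\to H^0_{[0,a]}(\CK)\to H^0_{[0,a)}(\CK),$$
the middle term is $N^\beta$ and the last term is $H^0_{\overline P}(\CK)$. The
first map is by definition the left or right multiplication by $B^\delta$.

(b) The same proof applies to $\BA_0^\gamma$. A ray now consists of divisors with
two points, of multiplicities $\delta$ and $\gamma-\delta$ from left to right. On
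it $f_y\le0$ exactly when $\delta(y)\ge0$.
\end{proof}

\subsection{Comparison with~\cite{bfs}}
We have $B=\fB$, as in~\cite{bfs,ksch}. Indeed, let $\hgt\gamma\ge2$. Then the
stalk and the costalk of the intermediate extension $\CI_0^\gamma$ at the origin
have no cohomology in degree $0$. By Lemma~\ref{cells}(b) with $y=0$, the first
fact says that $B^\gamma$ consists of decomposable elements. By the argument
for~\eqref{coinv}, a primitive element is a section supported on the main
diagonal, so the second fact says that it is zero.

For $z\in\fh_+$, Lemma~\ref{cells}(a) gives $\Phi(\CM)=N/\fB^+N=M$. In the model
$H^0_c(\BR^\beta,\CM^\beta)$ our action is extension by zero. Our coaction is the
transpose of extension by zero for the Verdier dual sheaf. Thus
$\theta_i,\epsilon_i$ are the operators of~\cite{bfs}, recalled
in~\cite[5.3]{fs}, and~\eqref{rel} is the relation~\cite[Part~0, 2.7(d)]{bfs}.

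\section{Smoothness and monodromy}\label{S:micro}

\subsection{Singular supports}
The tangent spaces of our strata are spanned by the vector fields on $\BC$
vanishing at $0$, whose flows preserve the strata. So $\sS(\CM^\beta)$ is a union
of closures $\Lambda_\Sigma$ of conormal bundles of strata $\Sigma$. We need two
general facts, valid for any field of coefficients.

(i) For a constructible complex $\CK$, the support of $\phi_f\CK$ is the set of
$t$ with $f(t)=0$ and
$(t,df)\in\sS(\CK)$~\cite[Theorem~3.4, Corollary~4.15]{ma}.

(ii) Let $Y$ be a closed submanifold and $\xi$ a conormal covector. Call a complex
{\em negligible} if its singular support does not contain $\xi$. If $\sS(\CK)$
lies over $Y$ near $\xi$, then $\CK$ is connected to a complex supported on $Y$ by
a chain of morphisms with negligible cones~\cite[Proposition~6.6.1]{ks}.

Call $\gamma\ne0$ {\em critical} for $z\in\fh$ if
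$(\gamma\cdot0,df_z)\in\sS(\CI^\gamma)$. Both $\CI^\gamma$ and $df_z$ are
translation invariant. Hence the set $Z_\gamma$ of such $z$ is a Zariski closed
subset of $\gamma^\perp$. By factorization, if $(t,df_z)\in\sS(\CI^\gamma)$, then
all multiplicities of $t$ are critical. If $(t,df_z)\in\sS(\CM^\beta)$, then its
multiplicities away from $0$ are critical. Let $V_z$ be the linear span of the
roots vanishing at $z$.

\begin{Prop}\label{critical}
Every degree which is critical for $z$ lies in $V_z$.
\end{Prop}

\begin{proof}
Let $\gamma\notin V_z$ be critical, of minimal height. The graph of $df_z$ meets
$\sS(\CI_0^\gamma)$ only over the origin, since any other point would express
$\gamma$ as a sum of smaller critical degrees. The two varieties have
complementary dimensions. So the intersection stays nonempty when $z$ is replaced
by a nearby $z'\in\gamma^\perp$.

If $z'$ lies on no other hyperplane $\delta^\perp$, $0<\delta\le\gamma$, the
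multiplicities of an intersection point are proportional to $\gamma$. Hence the
finitely many sets $Z_\delta$ with $\delta\le\gamma$ proportional to $\gamma$
cover a nonempty open subset of $\gamma^\perp$. One of them equals
$\gamma^\perp$. Those with $\delta\ne\gamma$ do not contain $z$, by minimality.
So $Z_\gamma=\gamma^\perp$, and the others are proper closed subsets.

Choose a general real $y\in\gamma^\perp$ outside these proper subsets. The graph
of $df_y$ meets $\sS(\CI_0^\gamma)$ exactly over the origin. By (i),
$\phi_{f_y}\CI_0^\gamma$ is a nonzero perverse sheaf supported at a point, so its
$H^0$ is nonzero. By Lemma~\ref{cells}(b) and Corollary~\ref{wall}(a), $\gamma$
is proportional to a root $\alpha\le\gamma$. Since $\gamma(z)=0$, we get
$\gamma\in V_z$, a contradiction.
\end{proof}

\begin{Cor}\label{simple}
Let $z\in\fh^\reg_{I/J}$ and $\xi=(0,-d\re f_z)$. Then $\CM^\beta$ is connected
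to a complex supported on $\BA^{\beta_J}$ by a chain of morphisms with negligible
cones.
\end{Cor}

\begin{proof}
By (ii) it suffices to show that $\Sigma\subset\BA^{\beta_J}$ whenever
$(0,df_z)\in\Lambda_\Sigma\subset\sS(\CM^\beta)$. Let $\delta$ be the degree of
the part of a divisor of $\Sigma$ which lies away from $0$. The closure of
$\Sigma$ lies in the closed submanifold $\BA^\delta\subset\BA^\beta$, and is
stable under the translations of $\BA^\delta$. Whether a covector belongs to
$\Lambda_\Sigma$ depends only on its restriction to $\BA^\delta$. Translating, we
find that $(t,df_z)\in\Lambda_\Sigma$ for the divisor $t$ with multiplicity
$\delta$ at $1$ and the rest at $0$. So $\delta$ is zero or critical. By
Proposition~\ref{critical}, $\delta\in V_z$, and hence $\delta\in\BN[J]$.
\end{proof}

\subsection{Proof of Theorem~A(a)}\label{smooth}
Let $S\subset\fh_{I/J}$ be closed. We prove at the same time that the natural
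morphism
\begin{equation}\label{base}
\phi_f(\sk_{\fh_{I/J}}\boxtimes\CK)|_{S\times\BA^\beta}\longrightarrow
\phi_f(\sk_S\boxtimes\CK)
\end{equation}
is invertible over $S\cap\fh^\reg_{I/J}$ for $\CK=\CM^\beta$. By dilation
invariance we may work near a point $(z,0)$.

If $\CK$ is negligible, both sides vanish near $(z,0)$. This follows from the
definition of the singular support, because
$\sS(\sk_S\boxtimes\CK)\subset T^*\fh_{I/J}\times\sS(\CK)$
by~\cite[Proposition~5.4.1]{ks}. So Corollary~\ref{simple} allows us to replace
$\CM^\beta$ by a complex $\CK$ supported on $\BA^{\beta_J}$. There $f$ vanishes
identically, and $\phi_f(\sk_S\boxtimes\CK)=\sk_S\boxtimes\CK$. All the
assertions follow. \qed

\subsection{Proof of Theorem~B}
Take $J=\emptyset$. By~\eqref{base} for $S=\{z\}$, the stalk of our local system
at $z\in\fh^\reg$ is $H^0_{\{\re f_z\le0\}}$. Let $S^\pm$ be the closed set where
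$\mp\im z_i\ge0$ for all $i$. Then $\re f\le0$ on
$$S^-\times(\bi\BR_{\ge0})^\beta\quad\text{and on}\quad
S^+\times(\bi\BR_{\le0})^\beta.$$
By~\eqref{coinv} and~\eqref{base}, an element of $N_l$ therefore defines a flat
section over $S^-\cap\fh^\reg$, and an element of $N_r$ defines one over
$S^+\cap\fh^\reg$. At a real point, the value of either section is given by the
quotient map of Lemma~\ref{cells}(a).

Thus $p_z^-$ sends $m\in M$ to the class of $m_l$, and $p_z^+$ sends it to the
class of $m_r$. By Proposition~\ref{key} and Lemma~\ref{cells}(a), the class of
$m_r$ equals the class of $(\Omega_zm)_l$. So $p_z^+=p_z^-\Omega_z$.

Finally, take a generic real line with direction in $\fh_+$. Its complexification
meets the root hyperplanes in distinct real points. The loops
$(p_z^-)^{-1}p_z^+$ with $z$ on the line generate the fundamental group of this
punctured complex line. By Zariski's theorem that group maps onto
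$\pi_1(\fh^\reg)$. \qed

\subsection{Proof of Theorem~A(b)}
Choose $z_\pm$ near a general point of $\alpha^\perp$. In degrees
$\gamma\le\alpha$ we have $C^\gamma_{z_+}\subset C^\gamma_{z_-}$. By
Lemma~\ref{slope}(b) the inclusion is strict exactly for $\gamma=\alpha$. Hence on
$M^\alpha$,
$$\Omega_{z_-}-\Omega_{z_+}=\sum_b\sF\big((\pi_{z_-}-\pi_{z_+})b\big)\,\sE(b^*),$$
where $b,b^*$ are dual bases of $\fB^\alpha$. Let $m$ span $M^0$. This operator is
nonzero provided that the pairing $(b,b')\mapsto\sE(b)\sF(b')m$ on $\fB^\alpha$
is nondegenerate.

Up to a nonzero factor, the pairing is unchanged if $\sF(x_i),\sE(x_i)$ are
replaced by $\theta_i,\epsilon_i$. By~\eqref{rel} it then becomes a polynomial in
the $q(\lambda,\alpha_i)^{-2}$ whose constant term is the form $(b,b')$. So it is
nondegenerate for generic $\lambda$, and $\Omega_{z_-}\ne\Omega_{z_+}$. The
corresponding loops differ by a small loop around $\alpha^\perp$. \qed

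\section{Iterated vanishing cycles}\label{S:iter}

\subsection{The two Coxeter structures}\label{coxeter}
The structures of~\cite[Definition~3.8(Aa)--(Ac)]{fs} consist of a category for
each subset of $I$, a local system of restriction functors for each inclusion, and
isomorphisms between specializations and compositions of these local systems. The
isomorphisms must satisfy the pentagon identity. We discuss chains
$J'\subset J\subset I$; other chains are obtained by replacing $I$ with a subset.

On the topological side the categories are $\FS_J$, with colours in $J$ and
weights in $X$. For $z\in\fh_{I/J}$ the function $f_z$ does not depend on the
points with colours in $J$. So~\eqref{factor} makes the sheaves
$\phi_{f_z}\CM^\beta$, for fixed $\beta-\beta_J$ and $z\in\fh^\reg_{I/J}$, a
factorizable sheaf for $J$ of highest weight $\lambda-\beta+\beta_J$. Their
smoothness along the strata follows from this factorization. Summing over
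$\beta-\beta_J$ and using~\ref{smooth}, we obtain a local system of functors
$\CR_{IJ}\colon\FS_I\to\FS_J$ on $\fh^\reg_{I/J}$. The stalk of
$\CR_{I\emptyset}$ at $\fh_+$ is $\Phi_I$. We need isomorphisms
\begin{equation}\label{phi}
\varphi_{IJJ'}\colon\on{Sp}_{\fh_{I/J}}\CR_{IJ'}\iso\CR_{JJ'}\circ\CR_{IJ}
\quad\text{on }\fh^\reg_{I/J}\times\fh^\reg_{J/J'}.
\end{equation}

On the algebraic side~\cite[4.1--4.4]{fs}, the stalks of the local systems at the
dominant chambers are the ordinary restriction functors $\CC_I\to\CC_J$. The
analogues of~\eqref{phi} are the identity there. The group $\pi_1(\fh^\reg)$ acts
on the forgetful functor of $\CC_I$ by the unique action which is given by
Lusztig's symmetries on the restrictions of integrable
$\dot\bU_\zeta$-modules~\cite[Proposition~4.2]{fs}. A loop in $\fh^\reg_{I/J}$
acts as its translate by a small dominant element of $\fh_{J/\emptyset}$.

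Write a point of $\fh_{I/J'}$ as $z'+z''$ with $z'\in\fh_{I/J}$ and
$z''\in\fh_{J/J'}$. Put $g=f(z',t)$ and $h=f(z'',t)$. Let $\CK$ be a complex on
$\BA^\beta$, pulled back to $\fh_{I/J'}\times\BA^\beta$. Apply
$R\Gamma_{\{\re(g+h)\le0\}}$ to the morphisms
$\CK\leftarrow R\Gamma_{\{\re g\le0\}}\CK\to\phi_g\CK$. After restriction to
$g=h=0$ we get
\begin{equation}\label{zigzag}
\phi_{g+h}\CK\longleftarrow R\Gamma_{\{\re g\le0,\ \re(g+h)\le0\}}\CK
\longrightarrow\phi_h\phi_g\CK.
\end{equation}

\begin{Prop}\label{iterate}
For $\CK=\CM^\beta$, both morphisms~\eqref{zigzag} are invertible over a
neighbourhood of $\fh^\reg_{I/J}$ in $\fh_{I/J'}$. They define an
isomorphism~\eqref{phi}.
\end{Prop}

\begin{proof}
By dilation invariance we may work near $z'\in\fh^\reg_{I/J}$, $z''=0$, $t=0$. If
$\CK$ is supported on $\BA^{\beta_J}$, both morphisms are the identity of
$\phi_h\CK$. So assume $\beta\ne\beta_J$; then $dg\ne0$. By
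Corollary~\ref{simple} it suffices to show that all three terms vanish near our
point when $\CK$ is negligible.

For the outer terms this is the argument of~\ref{smooth}.
By~\cite[Proposition~5.4.14]{ks}, the singular support of
$R\Gamma_{\{\re g\le0\}}\CK$ lies in $\sS(\CK)+\BR_{\ge0}\,d\re g$. So the middle
term vanishes unless $-d\re((1+a)g+h)\in\sS(\CK)$ for some $a\ge0$. After division
by $1+a$, the $t$-component of this covector is close to $\xi$, uniformly in $a$.
Hence this does not happen.

For small regular $z''$ we have $z'+z''\in\fh^\reg_{I/J'}$. By Theorem~A(a), the
sheaves $\phi_{g+h}\CM^\beta$ and $\phi_h\phi_g\CM^\beta$ are then supported on
$\BA^{\beta_{J'}}$, where $g=h=0$. The morphisms~\eqref{zigzag} are local, so they
respect factorization. Their target is invariant under positive dilations of
$z''$. Specializing along $z''=0$ gives~\eqref{phi}.
\end{proof}

\begin{Prop}\label{linear}
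Let $\iota_{IJ}\colon\Phi_I(\CM)\iso\Phi_J(\CR_{IJ}\CM)$ be the stalk of
$\varphi_{IJ\emptyset}$ at the dominant chambers.

{\rm (a)} The map $\iota_{IJ}$ preserves weights and commutes with $\theta_j$ and
$\epsilon_j$ for $j\in J$.

{\rm (b)} At the dominant chambers,
$\Phi_{J'}(\varphi_{IJJ'})\circ\iota_{IJ'}=\iota_{JJ'}\circ\iota_{IJ}$. The
isomorphisms~\eqref{phi} satisfy the pentagon identity.
\end{Prop}

\begin{proof}
Fix real dominant $z',z''$, with $z''$ small. For locally closed
$Z\subset\{\re g\le0\}$ there is a map
$$\tau_g\colon H_Z(\CM^\beta)=H_Z(R\Gamma_{\{\re g\le0\}}\CM^\beta)
\longrightarrow H_Z(\phi_g\CM^\beta).$$
It commutes with enlarging the support, with restriction to open subsets, and with
factorization of the points of colours in $J$. For $Z=(\bi\BR)^\beta$ we get
$\tau_g\colon N(\CM)\to N(\CR_{IJ}\CM)$. By~\eqref{base} for the real locus, this
map is flat in $z'$. For $J=\emptyset$ it is the quotient map $N\to M$.

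Both $\re g$ and $\re h$ vanish on $(\bi\BR)^\beta$. So a class with this support
lifts to the middle term of~\eqref{zigzag}, and
\begin{equation}\label{tau}
N(\varphi_{IJJ'})\circ\tau_{g+h}=\tau_h\circ\tau_g.
\end{equation}
For $J'=\emptyset$ this says that $\iota_{IJ}$ is induced by $\tau_g$.

(a) The coactions are restrictions to open subsets of $(\bi\BR)^\beta$. Hence
$\tau_g$ commutes with their components of degrees in $\BN[J]$. So it preserves
left coinvariants, and $\iota_{IJ}$ commutes with $\epsilon_j$. Right
multiplication by $x_j$ is given by the inclusions
$\re^{-1}(a)\subset\re^{-1}[0,a]\supset(\bi\BR)^\beta$, where $a$ has one point
of colour $j$ at $1$ and the rest at $0$. Since $z'_j=0$, all three sets lie in
$\{\re g=0\}$. Hence $\iota_{IJ}$ commutes with $\theta_j$. It preserves weights
by construction.

(b) The first assertion follows from~\eqref{tau} by passing to the quotients. It
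shows that the pentagon commutes at the dominant chambers after applying $\Phi$.
The functor $\Phi$ is exact and kills no nonzero object: if $\beta$ is minimal with
$\CM^\beta\ne0$, then $\CM^\beta$ is supported at the origin by~\eqref{factor}. So
$\Phi$ is faithful. The pentagon therefore commutes at one point of its connected
base, and hence everywhere.
\end{proof}

\subsection{Proof of Theorem~C}
For (a) it remains to identify the stalk at $z\in w\fh_+$ with $V$ by means of
$T'_{w^{-1},-1}\circ(p_z^-)^{-1}$. By Theorem~B, Lemma~\ref{pbw} and
Proposition~\ref{symm}, the path $p_z^+$ then acts by
$T'_{w^{-1},-1}\Omega_w=T'_{w^{-1},1}$.

In (b) the sum defining $\Omega_w$ is finite. It is an endomorphism of the
forgetful functor of $\CC_I$. Such an endomorphism is determined by its values on
the restrictions of integrable modules. Indeed, every object of $\CC_I$ is a
quotient of a sum of modules $\dot\bu1_\mu$, and $\dot\bu1_\mu$ embeds in
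${}^\omega\Lambda_\eta\otimes\Lambda_{\eta+\mu}$ for sufficiently dominant
$\eta$~\cite[25.2.1]{lu}. By Proposition~\ref{symm}, the algebraic action of
$(p_z^-)^{-1}p_z^+$ is therefore $\Omega_w$ on every object of $\CC_I$. By
Theorem~B and Lemma~\ref{pbw}, the topological and algebraic actions of
$\pi_1(\fh^\reg)$ on $\Phi_I(\CM)$ coincide for all $\CM$.

By Proposition~\ref{linear}(a), $\iota_{IJ}$ is an isomorphism
$\on{Res}\circ\,\Phi_I\iso\Phi_J\circ\CR_{IJ}$ of functors to $\CC_J$. It is a
stalk of the isomorphism of local systems $\varphi_{IJ\emptyset}$. So it carries
the monodromy along a translated loop in $\fh^\reg$ to the monodromy of $\CR_{IJ}$
along the original loop in $\fh^\reg_{I/J}$. The former is the algebraic action,
by the previous paragraph. Thus $\iota_{IJ}$ extends to an isomorphism of local
systems of functors. By Proposition~\ref{linear}(b), these isomorphisms
take~\eqref{phi} to its algebraic counterpart. \qed

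\section{Discussion}\label{S:disc}

\subsection{The remaining data}
Theorem~C(b) concerns the data (Aa)--(Ac) of~\cite[Definition~3.8]{fs}, which are
the data constructed on $\FS$ in that paper. The maps~(Ad) and the tensor
structures on the restriction functors can now be transported from $\CC$. For the
tensor structures there is no other choice: axiom~(Bii) determines them from the
tensor structures of~\cite{bfs} on the faithful functors $\Phi_J$.

We have defined~\eqref{phi} by~\eqref{zigzag}, and have not traced the $D$-module
construction of~\cite[Section~6]{fs} through the Riemann--Hilbert correspondence.
We also make no use of the reformulation by tilted functors in~\cite[7.2]{fs}.

\subsection{Other braidings}
In finite type, condition~\eqref{star} says that $\zeta^{2n}\ne1$ for
$1\le n\le d$, where $d\in\{1,2,3\}$ is the ratio of the squared root lengths. It
enters only in the comparison with Lusztig's symmetries. Theorems~A and~B and
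Propositions~\ref{iterate} and~\ref{linear} hold for every $q$. They describe the
restriction functors and their monodromy also at the excluded roots of unity and
around imaginary root hyperplanes, where no reflection is available.

\begin{thebibliography}{FKS}

\bibitem[AAH]{aah} N.~Andruskiewitsch, I.~Angiono, I.~Heckenberger, {\em On
finite GK-dimensional Nichols algebras of diagonal type}, Contemp. Math.
{\bf 728} (2019).

\bibitem[AT1]{at1} A.~Appel, V.~Toledano Laredo, {\em Monodromy of the Casimir
connection of a symmetrisable Kac--Moody algebra}, arXiv:1512.03041.

\bibitem[AT2]{at2} A.~Appel, V.~Toledano Laredo, {\em Pure braid group actions on
category $\mathcal O$ modules}, arXiv:2208.05331.

\bibitem[BFS]{bfs} R.~Bezrukavnikov, M.~Finkelberg, V.~Schechtman,
{\em Factorizable sheaves and quantum groups}, Lecture Notes in Math.
{\bf 1691}, Springer, 1998.

\bibitem[FKS]{fks} M.~Finkelberg, M.~Kapranov, V.~Schechtman, {\em Fourier--Sato
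transform on hyperplane arrangements}, arXiv:1712.07432.

\bibitem[FS]{fs} M.~Finkelberg, V.~Schechtman, {\em Microlocal approach to
Lusztig's symmetries}, in: Representation Theory and Algebraic Geometry, Trends
Math., Birkh\"auser, 2022, 57--83; arXiv:1401.5885.

\bibitem[H]{he} I.~Heckenberger, {\em The Weyl groupoid of a Nichols algebra of
diagonal type}, Invent. Math. {\bf 164} (2006).

\bibitem[HS]{hs} I.~Heckenberger, H.-J.~Schneider, {\em Right coideal subalgebras
of Nichols algebras and the Duflo order on the Weyl groupoid}, arXiv:0909.0293.

\bibitem[KaS]{ksch} M.~Kapranov, V.~Schechtman, {\em Shuffle algebras and
perverse sheaves}, arXiv:1904.09325.

\bibitem[KS]{ks} M.~Kashiwara, P.~Schapira, {\em Sheaves on manifolds},
Springer, 1990.

\bibitem[Kh]{kh} V.~Kharchenko, {\em A quantum analog of the
Poincar\'e--Birkhoff--Witt theorem}, Algebra and Logic {\bf 38} (1999).

\bibitem[KR]{kr} A.~N.~Kirillov, N.~Reshetikhin, {\em $q$-Weyl group and a
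multiplicative formula for universal $R$-matrices}, Comm. Math. Phys. {\bf 134}
(1990).

\bibitem[LS]{ls} S.~Levendorskii, Ya.~Soibelman, {\em Some applications of the
quantum Weyl groups}, J. Geom. Phys. {\bf 7} (1990).

\bibitem[L]{lu} G.~Lusztig, {\em Introduction to quantum groups},
Birkh\"auser, 1993.

\bibitem[M]{ma} D.~Massey, {\em A little microlocal Morse theory}, Math. Ann.
{\bf 321} (2001); arXiv:math/0006185.

\bibitem[ST]{st} A.~Semikhatov, I.~Tipunin, {\em The Nichols algebra of
screenings}, arXiv:1101.5810.

\bibitem[TL]{tl} V.~Toledano Laredo, {\em Quasi-Coxeter algebras, Dynkin diagram
cohomology and quantum Weyl groups}, arXiv:math/0506529; {\em Quasi-Coxeter
quasitriangular quasibialgebras and the Casimir connection}, arXiv:1601.04076.

\end{thebibliography}

\end{document}
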